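\documentclass[12pt]{amsart}
\usepackage[textwidth=420pt,marginratio=1:1]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\renewcommand\O{\mathcal O}
\newcommand\PP{\mathbb P}
\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\M{\mathcal M}
\newcommand\N{\mathcal N}
\newcommand\U{\mathcal U}
\newcommand\cC{\mathcal C}
\newcommand\cP{\mathcal P}
\newcommand\m{\mathfrak m}
\newcommand\bl{\mathbf l}
\newcommand\st{\mathrm{st}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Supp}{Supp}

\begin{document}
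\title[Stable reflexive sheaves and algebraic cycles]{Stable reflexive sheaves and spaces of algebraic cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the limit, for large Chern classes, of the rational homology of moduli spaces of stable sheaves on any smooth projective 3-fold $X$, in any rank coprime to the degree. Adding effective 1-cycles to stable reflexive sheaves gives compact spaces $\U(c_2)$. We prove that the direct limit of their homology is the homology of the space of algebraic 1-cycles on $X$. This is an analogue for 3-folds of Taubes' theorem on instantons. The limit is given by Lawson homology, and it does not depend on rank, determinant or polarization.

The proof uses a product formula which expresses the cohomology of the moduli space of torsion free sheaves, for $c_3\ll0$, in terms of $\U(c_2)$. Together the two results give the limiting cohomology of the Gieseker--Maruyama spaces. On $\PP^3$ it is a polynomial ring with Poincar\'e series $(1-t^2)\prod_{j>0}(1-t^{2j})^{-4}$.
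\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a connected smooth complex projective 3-fold with polarization $H$. Fix $r\geq 2$ and a line bundle $L$ such that $r$ and $L\cdot H^2$ are coprime. The $\mu$-stable torsion free sheaves of rank $r$, determinant $L$ and Chern classes $c_2\in H^4(X,\Q)$, $c_3\in\Z$ form a projective moduli space $\M(c_2,c_3)$. The reflexive ones form an open subset $\N(c_2,c_3)$. These spaces are usually singular and have many irreducible components.

Most of what is known about their topology concerns Euler characteristics. Gholampour and Kool \cite{GK} computed $e(\N(c_2,c_3))$ for $r=2$ and $X=\PP^3$ by torus localization, and they reduced $e(\M(c_2,c_3))$ to Quot schemes of reflexive sheaves; see also \cite{GKY}. Individual Betti numbers are much harder. Even for $X=\PP^3$, $r=2$, $c_1=-1$ and $c_2=1$, connectedness for all $c_3$ is a recent theorem \cite{ABJR}.

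On surfaces, the topology simplifies as $c_2$ grows. This was predicted for instantons by Atiyah and Jones \cite{AJ}. Taubes \cite{Tau} proved that, on any 4-manifold, the direct limit of the homology of the framed instanton moduli spaces is the homology of a mapping space. Coskun and Woolf \cite{CW} conjectured that the Betti numbers of moduli of sheaves on a surface have limits which do not depend on rank, determinant or polarization. The goal of this paper is to find the limit on 3-folds.

Let $\cC$ be the Chow monoid of effective 1-cycles on $X$. A sheaf $E\in\M(c_2,c_3)$ determines a pair
\[
u(E)=(E^{**},\gamma(E)),
\]
where $\gamma(E)\in\cC$ is the 1-cycle of $E^{**}/E$. We denote by $\U(c_2)$ the set of all pairs $(F,\gamma)$, where $F$ is $\mu$-stable and reflexive of rank $r$ and determinant $L$, $\gamma\in\cC$, and $c_2(F)+[\gamma]=c_2$. It is a compact polyhedron (Section 2), and it contains $\N(c_2,c_3)$ for every $c_3$. Such pairs are the higher-dimensional ideal instantons studied in \cite{GT,GSTW}.

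The monoid $\cC$ acts on $\U=\coprod_{c_2}\U(c_2)$ by adding cycles. For a space $Y$ with an action of $\cC$, let $H^{\st}_*(Y)$ be the direct limit of $H_*(Y,\Q)$ under all translations. By the group completion theorem, $H_*^{\st}(\cC)$ is the homology of the cycle space $\mathcal Z_1(X)=\Omega B\cC$. Its homotopy groups are the Lawson homology groups $L_1H_{2+i}(X)=\pi_i\mathcal Z_1(X)$ \cite{Law,Fri}. Our main result is the following.

\begin{theorem}\label{main}
Let $F_0$ be any $\mu$-stable reflexive sheaf of rank $r$ and determinant $L$. The map $\iota:\cC\to\U$, $\gamma\mapsto(F_0,\gamma)$, induces an isomorphism
\[
H_*(\mathcal Z_1(X),\Q)=H^{\st}_*(\cC)\ \xrightarrow{\ \cong\ }\ H^{\st}_*(\U).
\]
In particular, $H^{\st}_*(\U)$ does not depend on $r$, $L$ or $H$.
\end{theorem}

To pass between $\U$ and torsion free sheaves, we prove a product formula. On a surface, G\"ottsche's formula \cite[Prop.~3.1]{Got} splits the generating function of torsion free sheaves into that of vector bundles and a universal factor. On a 3-fold, $E^{**}/E$ can be 1-dimensional and no formula of this simple kind is available \cite{GK}. We show that one does hold in low cohomological degrees.

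Let $\mathbb E$ be a universal sheaf on $\M(c_2,c_3)\times X$. Normalize its Chern character by $\widetilde\ch=\ch(\mathbb E)\exp(-c_1(\mathbb E|_{\M\times pt})/r)$, and put
\[
\kappa(\alpha,j)=-\int_X\alpha\cdot\widetilde\ch_{3+j}\ \in H^{\deg\alpha+2j}(\M(c_2,c_3),\Q).
\]
Let $\Lambda$ be the free graded commutative $\Q$-algebra on symbols $\kappa(\alpha,j)$. Here $\alpha$ runs through a homogeneous basis of $H^*(X,\Q)$ containing $1$, $j\geq0$, and $(\alpha,j)\neq(1,0)$.

\begin{theorem}\label{product}
Fix $c_2$ and $k$. For all $c_3\ll0$ of the parity required by Riemann--Roch, the ring homomorphism
\[
H^*(\U(c_2),\Q)\otimes\Lambda\longrightarrow H^*(\M(c_2,c_3),\Q)
\]
is an isomorphism in degrees $\leq k$. The same holds for any closed subset of $\U(c_2)$ and its preimage under $u$.
\end{theorem}

For $X=\PP^3$ the limit is explicit. Adding a line gives maps $\U(c_2)\to\U(c_2+1)$. Through Theorem \ref{product}, these induce restriction maps between the cohomology groups of the spaces $\M(c_2,c_3)$ with $c_3\ll0$.

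\begin{corollary}\label{P3}
On $\PP^3$, for any coprime $r$ and $c_1$, the graded ring
\[
\varprojlim_{c_2}\ \lim_{c_3\to-\infty}H^*(\M(c_2,c_3),\Q)
\]
is a polynomial ring with three generators of degree $2$ and four generators of each even degree $\geq4$. Its Poincar\'e series is $(1-t^2)\prod_{j>0}(1-t^{2j})^{-4}$.
\end{corollary}

Like Taubes' theorem, Theorem \ref{main} computes a limit. We do not prove that $H_k(\U(c_2))$ is eventually constant, which would be the analogue of the Atiyah--Jones conjecture proved for $S^4$ in \cite{BHMM}.

Cycle spaces are related to vector bundles by the semi-topological $K$-theory of Friedlander and Walker \cite{FW}. There the rank tends to infinity and no stability condition is imposed, whereas our homotopies have to stay among stable sheaves of a fixed rank. For this we use a version of Horrocks' sum of extensions \cite{Hor} and show that it preserves stability (Section 4). Theorem \ref{product} is proved in Section 3, by computing the low degree cohomology of the Quot schemes which appear in \cite{GK}. Stability results for Hilbert and Quot schemes of points in a different limit, where the dimension of the ambient space grows, can be found in \cite{HJNTY,AGMMR}. Section 5 contains examples. \\

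\noindent\textbf{Notation.} Parameter spaces are reduced and carry the classical topology. Homology and cohomology have rational coefficients, and cohomology means sheaf cohomology. We write $\O(1)$ for a very ample multiple of $H$, and $|T|$ for the length of a 0-dimensional sheaf $T$. The \emph{torsion} of a sheaf of dimension $\leq1$ is its largest 0-dimensional subsheaf. The sheaf is \emph{pure} if its torsion is zero.

\section{Reflexive sheaves and cycles}

In this section we put a topology on $\U$ and collect the tools used later. \\

\noindent\emph{Boundedness.} For fixed $c_2$, the sheaves $F$ occurring in $\U(c_2)$ satisfy $c_2(F)\cdot H\leq c_2\cdot H$. By Maruyama's theorem, $\mu$-stable reflexive sheaves with fixed rank and determinant and with $c_2\cdot H$ bounded above form a bounded family \cite[Thm.~4.4]{Lan}. Hence the sheaves $F$ are bounded, and so are the degrees of the cycles $\gamma$.

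We use the following standard consequence of Noetherian induction.
\begin{enumerate}
\item[(B)] Let $C$ range over integral curves of bounded degree, and $G$ over a bounded family of non-zero torsion free $\O_C$-modules. Then there is a $b$ such that each $G$ contains $\O_C(-b)$ and embeds in a sum of copies of $\O_C(b)$.
\end{enumerate}
In particular, a bounded family of non-zero torsion free sheaves on $X$ admits non-zero maps to $\O_C(b)$, and the kernels are again bounded. Repeating this for the components of $\gamma$ and then removing points shows that $u:\M(c_2,c_3)\to\U(c_2)$ is surjective for $c_3\ll0$. We give $\U(c_2)$ the quotient topology.

\begin{lemma}\label{closed}
The space $\U(c_2)$ is a compact polyhedron and does not depend on $c_3$. All the maps $u$ are continuous, and so is the action $\U\times\cC\to\U$.
\end{lemma}

\begin{proof}
Fix the Chern classes of $E$ and $E'$, and consider the triples $(E,E',\delta)$ with $u(E')=u(E)+\delta$. The reflexive hulls of such $E$ lie in a finite union $\M'$ of moduli spaces. Consider the projective variety parametrizing a sheaf $G\in\M'$, two quotients $Q,Q'$ of $G$ of dimension $\leq1$ with the appropriate Chern classes, and a cycle $\delta$ with $[Q']=[Q]+\delta$ in $\cC$. Taking kernels maps this variety onto our set of triples, which is therefore Zariski closed.

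For $\delta=0$, we see that $u$ is the quotient by a closed semialgebraic equivalence relation on a compact semialgebraic set. Such a quotient is a compact semialgebraic set \cite{Bru}. The other statements follow because a map between compact Hausdorff spaces with closed graph is continuous.
\end{proof}

\noindent\emph{The lowest compactly supported degree.} For a variety $Y$, let
\[
\nu(Y)=\inf\{i\ |\ H^i_c(Y)\neq0\}\in\Z_{\geq0}\cup\{\infty\}.
\]
The long exact sequence and the Leray spectral sequence give the following rules.
\begin{enumerate}
\item[(i)] If $Y'\subset Y$ is closed, then $\nu(Y)\geq\min(\nu(Y'),\nu(Y\setminus Y'))$ and $\nu(Y')\geq\min(\nu(Y),\nu(Y\setminus Y')-1)$.
\item[(ii)] If all fibres of a morphism $Y\to B$ have $\nu\geq k$, then $\nu(Y)\geq k$.
\item[(iii)] The number $\nu$ is additive in products. It increases by $2d$ on passing to an affine bundle of rank $d$, and by $h^2$ on passing to a principal $\GL_h$-bundle.
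\end{enumerate}

We also use the Leray--Hirsch theorem in the following form. Let $f:Y\to B$ be a map of compact Hausdorff spaces. Let $A\to H^*(Y)$ be a map of graded vector spaces such that $A\to H^*(f^{-1}(b))$ is bijective in degrees $\leq k$ for all $b$. Then $H^*(B)\otimes A\to H^*(Y)$ is bijective in degrees $\leq k$. Indeed, by proper base change, the cone of $\Q_B\otimes A^{\leq k}\to Rf_*\Q$ lies in degrees $>k$. The case $A=\Q$ is the Vietoris--Begle theorem.

\section{Quot schemes of torsion free sheaves}

In this section we prove Theorem \ref{product} by showing that every fibre of $u$ has cohomology $\Lambda$ in low degrees. On a Quot scheme with universal quotient $\mathcal Q$, we set $\kappa(\alpha,j)=\int_X\alpha\cdot\ch_{3+j}(\mathcal Q)$. On the fibres of $u$ this agrees with the classes of the introduction.

\subsection{Points}

Let $\Quot^n(G)$ parametrize the subsheaves of $G$ of colength $n$. It is essential that the bound in the next result does not depend on $K$.

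\begin{proposition}\label{points}
Let $K$ be a non-zero torsion free sheaf on $X$ and let $n\geq k^2+k$. Then $\Lambda\to H^*(\Quot^n(K))$ is an isomorphism in degrees $<k$.
\end{proposition}

We compare $K$ with $\O^N\oplus K$ for large $N$. For a 0-dimensional sheaf $T$, define
\[
Z^n(G,T)=\{(G',\phi)\ |\ G'\in\Quot^n(G),\ \phi\in\Hom(G',T)\}.
\]

\begin{lemma}\label{many}
Let $G=\O^N\oplus K$, with $N$ large in terms of $n$ and $|T|$. Then:
\begin{enumerate}
\item[$\mathrm{(a)}$] $\Lambda\to H^*(\Quot^n(G))$ is an isomorphism in degrees $\leq n$;
\item[$\mathrm{(b)}$] if $T\neq0$, then $\nu(Z^n(G,T))\geq2N|T|+n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $y\in X$ and $a\leq n$. Let $R$ be the affine variety of $\O_{X,y}$-module structures on $\C^a$ together with a homomorphism $K\to\C^a$. After choosing local parameters, a module structure is a triple of commuting nilpotent matrices. So $R$ is a closed invariant subset of the null cone of a representation of $\GL_a$. An affine variety with an action of a reductive group deformation retracts onto its Kempf--Ness set \cite{Nee}. Hence every non-empty closed invariant subset $S\subset R$ is contractible.

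The Quot scheme of length $a$ quotients of $G$ supported at $y$ is
\[
(R\times\Hom(\C^N,\C^a))^\circ/\GL_a,
\]
where $\circ$ indicates that $G\to\C^a$ is surjective. Let $\Quot_S$ be the closed subset defined by $S$. The non-surjective locus in $S\times\Hom(\C^N,\C^a)$ is contained in $S\times\{\rk<a\}$. So local cohomology along it vanishes in degrees $<2(N-a+1)$. It follows that
\begin{equation}\label{BGL}
H^i(B\GL_a)\cong H^i(\Quot_S)\quad\text{for }i\leq2(N-a).
\end{equation}

Let $\pi:\Quot^n(G)\to\Sym^nX$ be the support map and put $N'=\lfloor N/n\rfloor$. Taking the direct sum of $n$ length one quotients of $\O^{N'}$ gives a map $(X\times\PP^{N'-1})^n\to\Quot^n(G)$. Let $\rho$ be its composition with $\pi$. Pull-back and averaging give a map $R\pi_*\Q\to(R\rho_*\Q)^{S_n}$. By \eqref{BGL} and the splitting principle, it is an isomorphism on stalks in a range of degrees which grows with $N$. Therefore, for every open $U\subset X$,
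\begin{equation}\label{sym}
H^*_c(\Quot^n(G|_U))\cong\Sym^n(H^*_c(U)[t])\quad\text{in degrees }\leq n,
\end{equation}
where $\deg t=2$. For $U=X$, the right hand side is, in these degrees, freely generated by the power sums of the classes $\alpha t^j\neq1$. By Grothendieck--Riemann--Roch, $\kappa(\alpha,j)$ maps to the power sum of $\alpha t^j/j!$ plus power sums involving lower powers of $t$. This proves (a).

For (b), let $U=X\setminus\Supp T$ and stratify by the lengths $a_y$ of $G/G'$ at the points $y\in\Supp T$. Each stratum is a product $\Quot^{n-\sum a_y}(G|_U)\times\prod_yZ_y$. Here $Z_y$ is the part of $Z^{a_y}(G,T_y)$ where the quotient is supported at $y$. Since $H^0_c(U)=0$, equation \eqref{sym} shows that the first factor has $\nu\geq n-\sum a_y$. It remains to show that $\nu(Z_y)\geq2N|T_y|+2a$, where $a=a_y$.

Let $K^\bullet=[K\to G/G']$, placed in degrees $0$ and $1$. The triangle $K^\bullet\to G'\to\O^N$ gives
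\[
\hom(G',T_y)=N|T_y|+\hom(K^\bullet,T_y)-\hom(K^\bullet,T_y[-1]).
\]
So $\hom(G',T_y)$ is an invariant upper semicontinuous function on $R$. It is at least $(N-a)|T_y|$, and it takes its maximum $j_0$ at the origin. There $G'\cong\m_y^{\oplus a}\oplus\O^{N-a}\oplus K$. We have $\hom(\m_y,T_y)=|T_y|+b_1-b_0$, where $b_i$ are the Betti numbers of the Matlis dual of $T_y$. Moreover $b_1>b_0$, because the support has codimension $>1$. Hence $j_0\geq N|T_y|+a$.

The part of $Z_y$ where $\hom(G',T_y)=j_0$ has $\nu\geq2j_0$. For $j<j_0$, the locus where $\hom(G',T_y)=j$ is the difference of two closed subsets which both satisfy \eqref{BGL}. The corresponding part of $Z_y$ therefore has $\nu\geq2j+2(N-a)$. This is enough when $N$ is large.
\end{proof}

The next lemma makes our induction terminate. It combines the Fourier--Sato transform \cite[Sect.~3.7]{KS} with an observation which goes back to the count of commuting matrices in \cite{FF}: the freedom in choosing the last matrix compensates for the stabilizer of the others.

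\begin{lemma}\label{inertia}
Let $T_1,\dots,T_s$ be 0-dimensional sheaves of lengths $l_1,\dots,l_s$. Put $l=\sum l_i$ and $\sigma=\sum_{i<j}l_il_j$. Let $W$ be the variety of pairs consisting of
\begin{itemize}
\item a block upper triangular $\O_X$-module structure $T$ on $\bigoplus_i\Gamma(T_i)$ with diagonal blocks $T_i$, and
\item a homomorphism $K\to T$.
\end{itemize}
If $K$ is non-zero and torsion free, then $\nu(W)\geq2\sigma+2l$.
\end{lemma}

\begin{proof}
Complete at the finitely many points in the supports. The completed ring is $S[[z]]$, where $S$ is a product of power series rings in two variables. Let $e=\rk K$. For general coordinates, $\widehat K$ embeds in $S[[z]]^e$ with quotient killed by a Weierstrass polynomial $f$. Let $A\subset\widehat K$ consist of the polynomials in $z$ of degree $<\deg f$, and let $A'=A\oplus fS^e$. Weierstrass division gives $\widehat K=A\oplus fS[[z]]^e$ and $zA\subset A'$.

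A module structure $T$ consists of an $S$-module structure $\epsilon$ and an $S$-linear operator $\zeta$, both triangular with given diagonal. Put $V_0=\Hom_S(A',T)$ and $V_1=\Hom_S(A,T)$. These spaces depend only on $\epsilon$. Their dimensions satisfy $v_0-v_1=el$, and restriction $V_0\to V_1$ is surjective. Moreover, $\Hom(K,T)$ is the kernel of
\[
d:V_0\to V_1,\qquad (d\psi)(a)=\psi(za)-\zeta\psi(a).
\]
We stratify by $v_1$, so that $V_0$ and $V_1$ become vector bundles, and work on one stratum.

Let $W'$ be the variety of triples $(\epsilon,\zeta,J)$ with $J\in V_1^*$ and $J\circ d=0$. Consider the set of $(\epsilon,\zeta,\psi,J)$ with $\operatorname{Re}J(d\psi)\geq0$. A closed half-space has no compactly supported cohomology. Forgetting $J$ shows that this set has compactly supported cohomology $H^*_c(W)[-2v_1]$. Forgetting $\psi$ gives $H^*_c(W')[-2v_0]$. Hence $\nu(W)=\nu(W')+2el$.

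The group $\Gamma$ of block unipotent matrices has dimension $\sigma$, and the projection $(\epsilon,\zeta,J)\mapsto(\epsilon,J)$ is $\Gamma$-equivariant. Let $\mathfrak n$ be the space of strictly block triangular $S$-linear operators $\xi$ with $J(\xi\circ v)=0$ for all $v\in V_1$. The fibre of $W'$ over $(\epsilon,J)$ is empty or a torsor under $\mathfrak n$. The stabilizer of $(\epsilon,J)$ is $1+\mathfrak n$. So the preimage in $W'$ of a $\Gamma$-orbit is empty or a contractible complex manifold of dimension $\sigma$. By Rosenlicht's theorem, the space of pairs $(\epsilon,J)$ has an invariant stratification whose strata admit geometric quotients. Rules (i) and (ii) give $\nu(W')\geq2\sigma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{points}]
Fix $N\gg n$. Let $\bl=(l_1,\dots,l_s)$ be a sequence of positive integers with $s\geq1$ and $l=\sum l_i\leq n$. Put $\sigma_\bl=\sum_{i<j}l_il_j$. Let $B_\bl$ parametrize quotients $\O^N\to T_i$ of lengths $l_i$ together with a triangular module structure $T$ as in Lemma \ref{inertia}. Let $Y_\bl$ and $Y^+_\bl$ be the varieties over $B_\bl$ with fibres $Z^{n-l}(K,T)$ and $Z^{n-l}(\O^N\oplus K,T)$ respectively. We claim that
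\begin{equation}\label{claim}
\nu(Y_\bl)-2\sigma_\bl\geq k+s.
\end{equation}
For $l\geq k$ this follows from Lemma \ref{inertia}, applied to the subsheaves of $K$ of colength $n-l$, because $2l\geq k+s$. For $l<k$ we use descending induction on $l$.

Stratify $Y^+_\bl$ by the length $l'$ of $T'=\O^N/(G'\cap\O^N)$. The stratum $l'=0$ is closed, and it is a vector bundle of rank $Nl$ over $Y_\bl$. In general, a pair $(G',\phi)$ is the same as a quotient of $T\oplus\O^N\oplus K$ into which $T$ injects. Let $T''$ be the image of $T\oplus\O^N$ in this quotient. Then the pair is equivalent to the following data:
\begin{itemize}
\item an extension $T''$ of $T'$ by $T$, with a lift of $\O^N\to T'$ to $T''$;
\item a subsheaf $K'\subset K$ of colength $n-l-l'$, with a map $K'\to T''$.
\end{itemize}
The quotient is recovered as the push-out of $K\leftarrow K'\to T''$. Suppose $l'>0$. Choosing a linear splitting of $T''\to T'$ gives an affine bundle of rank $ll'$ over the stratum. Forgetting the lift makes the same space an affine bundle of rank $Nl$ over $Y_{\bl,l'}$. So the stratum has $\nu=\nu(Y_{\bl,l'})+2Nl-2ll'$.

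We have $\sigma_{\bl,l'}=\sigma_\bl+ll'$. Rule (i) and Lemma \ref{many}(b) now give
\[
\nu(Y_\bl)-2\sigma_\bl\ \geq\ \min\Big(n-l-2\sigma_\bl,\ \min_{l'>0}\big(\nu(Y_{\bl,l'})-2\sigma_{\bl,l'}\big)-1\Big).
\]
The second entry is at least $k+s$ by induction. The first is at least $n-l-l^2\geq2k$. This proves \eqref{claim}.

The complement of the closed subset $\Quot^n(K)$ in $\Quot^n(\O^N\oplus K)$ is stratified by the varieties $Y_\bl$ with $s=1$. So it has $\nu\geq k+1$, and the result follows from Lemma \ref{many}(a).
\end{proof}

\subsection{Curves}

For a coherent sheaf $G$ and $\gamma\in\cC$, let $\Quot(G,\gamma,\chi)$ be the projective variety of quotients of dimension $\leq1$ with cycle $\gamma$ and Euler characteristic $\chi$. We first show that quotients with little torsion do not contribute in low degrees.

\begin{lemma}\label{little}
Let $G$ range over a bounded family and $\gamma$ over cycles of bounded degree. Fix $k$ and $\ell$. There is a $\chi_0$ such that, for $\chi\geq\chi_0$, the locus in $\Quot(G,\gamma,\chi)$ where the torsion has length $\ell$ satisfies $\nu\geq k$.
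\end{lemma}

\begin{proof}
We may assume $\gamma\neq0$. For a quotient $Q$, let $Q_1\subset Q$ be the preimage of the first Harder--Narasimhan factor of $Q/\mathrm{torsion}$. Let $K\subset G$ be the preimage of $Q_1$. Stratify by Harder--Narasimhan type. Up to a homeomorphism, $Q_1$ and $K$ form flat families on each stratum $Y$.

The slope of $Q_1/\mathrm{torsion}$ is at least $(\chi-\ell)/\deg\gamma$. Semistable 1-dimensional sheaves of bounded degree are bounded up to twist. So there is an integer $t$, depending on $Y$ and tending to infinity with $\chi$, such that $Q_1(-t)$ is 0-regular and lies in a fixed bounded family. Choosing a basis of $H^0(Q_1(-t))$ gives a principal $\GL_h$-bundle $\widetilde Y\to Y$, with $h$ bounded.

Map $\widetilde Y$ to a product of two Quot schemes by recording $K\subset G$ and $\O^h\to Q_1(-t)$. A non-empty fibre is the set $\mathrm{Surj}(K,Q_1)$ of \emph{all} surjections $K\to Q_1$, because each of them defines a quotient of $G$ with the same torsion, Harder--Narasimhan factors and cycle. By rules (ii) and (iii), it suffices to show that $\nu(\mathrm{Surj}(K,Q_1))$ tends to infinity with $t$, uniformly.

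Let $P_s$ parametrize maps $\psi:K\to Q_1$ together with $s$ quotients of $Q_1$ of length one, each of which kills $\psi$. The map $P_1\to P_0=\Hom(K,Q_1)$ is proper. Its image is the set of non-surjective maps, and the $P_s$ are its fibre powers. Cohomological descent \cite[5.3]{Del} gives a spectral sequence
\[
E_1^{s,i}=H^i_c(P_s)\Longrightarrow H^{s+i}_c(\mathrm{Surj}(K,Q_1)),\qquad s,i\geq0.
\]
The fibres of $P_s\to\Quot^1(Q_1)^s$ are vector spaces $\Hom(K,Q')$, where $Q'\subset Q_1$ is the intersection of the $s$ kernels. It remains to show that, for fixed $s$, their dimensions tend to infinity.

Let $C$ be a 1-dimensional component of $\Supp Q_1$, with ideal $I$ and generic point $\eta$. By (B), $Q_1$ contains $\O_C(t-b)$ with $b$ bounded. Multiplying by $s$ linear forms shows that $Q'$ contains $\O_C(t-b-s)$.

On the other hand, $K_\eta$ is non-zero and contains $I^{\deg\gamma}G_\eta$. By Nakayama's lemma, there is a least $j\leq\deg\gamma$ with $K_\eta\not\subset I^{j+1}G_\eta$. The map $K\to(G/I^{j+1}G)/\mathrm{torsion}$ is non-zero, and its image is killed by $I$. Apply (B) to the subsheaf of the target killed by $I$. This gives a non-zero map $K\to\O_C(b')$ with $b'$ bounded. Hence
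\[
\hom(K,Q')\geq h^0(\O_C(t-b-b'-s))>t-b-b'-s.\qedhere
\]
\end{proof}

Let $\cP(G,\gamma)$ be the set of pure quotients of $G$ with cycle $\gamma$. Let $\cP_\chi(G,\gamma)$ consist of those with Euler characteristic $\leq\chi$. Dividing by torsion makes $\cP_\chi(G,\gamma)$ a quotient of $\coprod_{\chi'\leq\chi}\Quot(G,\gamma,\chi')$, and we give it the quotient topology. We use the following fact.
\begin{enumerate}
\item[$(*)$] In a family of maps $K\to Q$, with $Q$ flat of relative dimension $\leq1$, the locus where the image is 0-dimensional is closed.
\end{enumerate}
This holds because the degree of the cokernel is upper semicontinuous. By $(*)$, our equivalence relation is closed. So the $\cP_\chi(G,\gamma)$ form an increasing sequence of compact semialgebraic sets. We write $H_*(\cP(G,\gamma))$ for the direct limit of their homology.

The difference $\cP_\chi\setminus\cP_{\chi-1}$ is the locus of Lemma \ref{little} with $\ell=0$. Hence in any fixed degree the limit is attained for $\chi\geq\chi_0$, with $\chi_0$ uniform in bounded families. The next lemma is a relative of Gaitsgory's contractibility of spaces of rational maps \cite{Gai}.

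\begin{lemma}\label{acyclic}
The space $\cP(G,\gamma)$ is acyclic in each of the following cases:
\begin{enumerate}
\item[$\mathrm{(a)}$] $\gamma=C$ is an integral curve contained in $\Supp G$;
\item[$\mathrm{(b)}$] $G$ is non-zero and torsion free on $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The set $\cP(G,C)$ is the projective space of hyperplanes in $G\otimes\C(C)$. Choose a map $\O_C(-b)^e\to G|_C$ which is generically bijective. It induces a bijection $\cP(G,C)\cong\cP(\O_C^e,C)$ which changes Euler characteristics by a bounded amount. By $(*)$ this bijection has closed graph. So we may take $G=\O_C^e$.

For $e=1$ the space is a point. For $e>1$, the complement of the closed subset $\cP(\O_C^{e-1},C)$ is $W=\C(C)^{e-1}$. Here $f\in W$ corresponds to the image of $(1,f):\O_C^e\to\C(C)$. Put $W_\chi=W\cap\cP_\chi$. By induction on $e$, it suffices to show that $W_\chi\subset W_{\chi'}$ is zero on Borel--Moore homology for $\chi'\gg\chi$.

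The set $W_\chi$ is stable under multiplication by $\C^*$. Choose $g\in W$ with $-g\notin W_\chi$. The map $(f,\lambda,\tau)\mapsto\lambda f+\tau g$ sends each $W_{\chi_1}\times\C^2$ into some $W_{\chi_2}$. It is continuous, since its graph in $W_{\chi_1}\times\C^2\times\cP_{\chi_2}$ is closed by $(*)$. We claim that
\[
W_\chi\times[0,\infty)\to W_{\chi'},\qquad(f,\tau)\mapsto f+\tau g,
\]
is proper. Suppose $h_j=f_j+\tau_jg$ converges. If the $\tau_j$ converge, then so do the $f_j$. If $\tau_j\to\infty$, then the points $f_j/\tau_j=h_j/\tau_j-g$ of $W_\chi$ converge to $-g$, a contradiction. This proves the claim. Since $W_\chi\times[0,\infty)$ has no Borel--Moore homology, (a) follows.

(b) Write $\gamma=C_1+\dots+C_s$ with $C_i$ integral. Consider chains $G=K_0\supset K_1\supset\dots\supset K_s$ in which $K_{i-1}/K_i$ is pure with cycle $C_i$, as well as chains with some members omitted. Bounding each $\chi(G/K_i)$ by a number $\chi_i$ gives compact spaces of chains. They are topologized as above, using flag Quot schemes.

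Suppose that $K_{i-1}$ and $K_i$ are both present. The map which forgets $K_i$ has fibres of the form $\cP_\chi(K_{i-1}/K',C_i)$, where $K'$ is the next member of the chain or zero. Fix the bounds on the other members. Then the sheaves $K_{i-1}/K'$ are bounded. By (a) and Lemma \ref{little}, for $\chi_i\gg0$ all fibres are acyclic in any given range of degrees. By Vietoris--Begle, forgetting $K_i$ is an isomorphism on homology in the direct limit.

Forgetting $K_s,\dots,K_1$ in turn shows that the space of full chains is acyclic. Forgetting only $K_{s-1},\dots,K_1$ shows that it has the homology of $\cP(G,\gamma)$.
\end{proof}

\subsection{The product formula}

\begin{proof}[Proof of Theorem \ref{product}]
Stable sheaves are simple. So the fibre of $u:\M(c_2,c_3)\to\U(c_2)$ over $(F,\gamma)$ is homeomorphic to $\Quot(F,\gamma,\chi)$, where $\chi=\chi(F)-\chi(E)$. The pairs $(F,\gamma)$ are bounded, and $\chi\to\infty$ uniformly as $c_3\to-\infty$. By Leray--Hirsch, it suffices to show that $\Lambda\to H^*(\Quot(F,\gamma,\chi))$ is bijective in degrees $\leq k$ for $\chi\geq\chi_0$, with $\chi_0$ uniform.

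Consider the map $\Quot(F,\gamma,\chi)\to\cP_\chi(F,\gamma)$. Its fibre over a pure quotient $F/K$ with Euler characteristic $\chi-n$ is $\Quot^n(K)$. Let $n_0=(k+1)(k+2)$ and let $Y$ be the preimage of $\cP_{\chi-n_0}(F,\gamma)$. Proposition \ref{points} and Leray--Hirsch give
\[
H^*(Y)\cong H^*(\cP_{\chi-n_0}(F,\gamma))\otimes\Lambda\quad\text{in degrees }\leq k.
\]
For large $\chi$, the first factor is $\Q$ in these degrees, by Lemmas \ref{little} and \ref{acyclic}. The complement of $Y$ consists of the quotients whose torsion has length $<n_0$. For large $\chi$ it has $\nu\geq k+2$, by Lemma \ref{little}. So restriction to $Y$ is bijective in degrees $\leq k$.
\end{proof}

\section{The limit of large second Chern class}

In this section we prove Theorem \ref{main}. We write every sheaf as an extension of a twisted ideal sheaf by a fixed vector bundle. We then move the extension class along a straight line to a constant class supported on an auxiliary curve.

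\subsection{Sheaves with sections}

Let $\M$ be a finite union of spaces $\M(c_2,c_3)$ and fix $k$. For $m\gg0$ put
\[
V=\O(-m)^{r-1},\qquad L'=L((r-1)m).
\]
Let $\M^\circ$ be the moduli space of triples $(E,\theta,\sigma)$, where $E\in\M$, $\theta:\det E\cong L$, and $\sigma:V\to E$ is injective on fibres outside a closed subset of codimension $\geq2$. It is the quotient, by a free action of $\C^*$, of an open subset of a vector bundle over a principal $\C^*$-bundle on $\M$. The projection $p:\M^\circ\to\M$ is smooth. Its fibre over $E$ is the quotient of an open subset of $\Hom(V,E)$ by the $r$-th roots of unity.

\begin{lemma}\label{sections}
For $m\gg0$, the fibres of $p$ are acyclic in degrees $\leq k+1$. Consequently, for every closed subvariety $Y\subset\M$, the map $H_i(p^{-1}Y)\to H_i(Y)$ is bijective for $i\leq k$.
\end{lemma}

\begin{proof}
Choose $j$ disjoint smooth complete intersection curves $\Gamma_1,\dots,\Gamma_j$ of bounded degree along which $E$ is locally free. By boundedness, for $m\gg0$ independent of $E$, the map $\Hom(V,E)\to\bigoplus_i\Hom(V,E|_{\Gamma_i})$ is surjective and $E(m)$ is globally generated. A general map $V\to E|_{\Gamma_i}$ is injective on all fibres. A map $\sigma$ which drops rank along a divisor does so somewhere on every $\Gamma_i$. So such maps have codimension $\geq j$ in $\Hom(V,E)$. Taking $j$ large gives the first statement. The second holds for any smooth morphism whose fibres are acyclic in this range.
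\end{proof}

For $(E,\theta,\sigma)\in\M^\circ$, the saturation of $V$ in $E^{**}$ is reflexive and agrees with $V$ in codimension one. So it equals $V$, and $E/V$ is torsion free. We obtain a flat family of extensions
\[
e:\qquad0\to V\to E\to I_Z\otimes L'\to0
\]
over $\M^\circ$, with $\dim Z\leq1$. The choice of $\theta$ ensures that no line bundle pulled back from $\M^\circ$ appears in the last term. Taking the cycle of $Z$ gives a continuous map $z:\M^\circ\to\cC$.

\subsection{The homotopy}

\begin{proposition}\label{homotopy}
There are a cycle $\delta\in\cC$ and a point $u_*\in\U$ such that the two maps
\[
u\circ p+\delta,\quad u_*+z\ :\ \M^\circ\longrightarrow\U
\]
are homotopic.
\end{proposition}

\begin{proof}
Let $Z_1,\dots,Z_{r-1}$ be disjoint smooth connected curves, each the complete intersection of two divisors in $|\O(N)|$. We take $N$ so large that the following hold.
\begin{enumerate}
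\item[(1)] We have $\deg Z_i>\deg Z$ at all points of $\M^\circ$. In particular $Z_i\not\subset Z$.
\item[(2)] The curve $Z_i$ lies on no effective divisor of degree $\leq B$. The constant $B$ depends only on $X$, $H$, $r$, $L$ and $m$, and is specified below.
\item[(3)] There is a class $e_i\in\Ext^1(I_{Z_i}\otimes L',\O(-m))$ which is non-zero at the generic point of $Z_i$.
\end{enumerate}
Condition (2) follows from the Koszul resolution of $I_{Z_i}$, since effective divisors of degree $\leq B$ form a bounded family. For (3), use the exact sequence
\[
\Ext^1(I_{Z_i}\otimes L',\O(-m))\to H^0(Z_i,L'^{-1}(2N-m))\to H^2(X,L'^{-1}(-m)).
\]
The dimension of the middle term tends to infinity with $N$, and the last term is fixed.

Let $Z_*=\bigsqcup_iZ_i$ and $\delta=[Z_*]$. The pull-backs of the $e_i$ are the components of a class $e_*\in\Ext^1(I_{Z_*}\otimes L',V)$. Let $E_*$ be the corresponding extension. Take a point of $\M^\circ$, an ideal $J\subset I_Z\cap I_{Z_*}$ of finite colength, and $\tau\in\C$. Define a torsion free sheaf $E_\tau$ by the extension
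\[
0\to V\to E_\tau\to J\otimes L'\to0
\]
with class $(1-\tau)e+\tau e_*$, where both classes are pulled back to $J\otimes L'$. \\

\noindent\emph{Stability.} The sheaf $E_0$ is a subsheaf of $E$ with quotient of dimension $\leq1$, so it is $\mu$-stable. Let $\tau\neq0$. Suppose that $G\subset E_\tau$ is saturated, with $0<\rk G<r$ and $\mu(G)\geq\mu(E_\tau)$. The bundle $V$ is semistable of smaller slope, so $G\not\subset V$. Hence $V'=G\cap V$ is saturated in $V$ of rank $\rho\leq r-2$, and
\[
G/V'=I_W(-D)\otimes L'\subset J\otimes L',
\]
with $D$ effective and $\dim W\leq1$. We have $\deg V'\leq0$ and
\[
\deg V'+\deg L'-\deg D\geq(\rho+1)\mu(E_\tau).
\]
So $\deg D$ and $|\deg V'|$ are bounded independently of $N$.

Choose $i$ such that the $i$-th summand of $V$ is not contained in $V'$. Exterior multiplication gives a map $V\to\bigwedge^{\rho+1}V\otimes(\det V')^{-1}$ with kernel $V'$. A suitable component of it is a map
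\[
\lambda:V\to\O(-(\rho+1)m)\otimes(\det V')^{-1}
\]
which kills $V'$ and is non-zero on the $i$-th summand. On that summand, $\lambda$ vanishes along a divisor $D'$ whose degree is again bounded independently of $N$. We take for $B$ a common bound for $\deg D$ and $\deg D'$.

Localize at the generic point $\eta$ of $Z_i$. The ring $\O_\eta$ is regular of dimension two, and $J_\eta=\m_\eta$. The classes $e$ and $e_j$, for $j\neq i$, vanish at $\eta$. By (2), $\eta$ lies neither on $D$ nor on $D'$. So the push-out of $E_\tau$ along $\lambda$ has as its class a unit times $\tau e_i$, which is non-zero in $\Ext^1(\m_\eta,\O_\eta)$. On the other hand, $G$ splits this push-out over the $\m_\eta$-primary ideal $I_{W,\eta}$. But the map
\[
\Ext^1(\m_\eta,\O_\eta)\to\Ext^1(I_{W,\eta},\O_\eta)
\]
is injective, since $\Ext^1(\m_\eta/I_{W,\eta},\O_\eta)=0$. This contradiction shows that $E_\tau$ is $\mu$-stable. The sheaf $E_*$ contains $E_1$ with quotient of dimension $\leq1$, so it is $\mu$-stable as well. Put $u_*=u(E_*)$. \\

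\noindent\emph{Continuity.} The ideals $I_Z\cap I_{Z_*}$ need not form a flat family, which is why we introduced $J$. Let $S$ parametrize a point of $\M^\circ$ together with an ideal $J\subset I_Z\cap I_{Z_*}$ such that $\O/J$ has the Hilbert polynomial of $\O_Z\oplus\O_{Z_*}$. By (1), such a $J$ has finite colength in $I_Z\cap I_{Z_*}$. The map $S\to\M^\circ$ is proper and surjective.

The sheaves $E_\tau$ form a flat family of stable sheaves over $S\times\C$. So $u(E_\tau)$ is continuous on $S\times[0,1]$, by Lemma \ref{closed}. It does not depend on $J$, because $E_\tau$ has finite colength in the corresponding extension of $(I_Z\cap I_{Z_*})\otimes L'$. Therefore it descends to a continuous map $\M^\circ\times[0,1]\to\U$. The inclusions $E_0\subset E$ and $E_1\subset E_*$ give
\[
u(E_0)=u(E)+\delta,\qquad u(E_1)=u_*+[Z].\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
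Fix $k$ and $c_2$, and take $c_3\ll0$ as in Theorem \ref{product}. Let $\M$ be the union of $\M(c_2,c_3)$ and the moduli space containing $F_0$. Choose $m$ as in Lemma \ref{sections}. Let $z_0\in\cC$ be the value of $z$ at some point of $p^{-1}(F_0)$. We write translation of homology classes additively. \\

\noindent\emph{Surjectivity.} Let $\alpha\in H_k(\U(c_2))$. By Theorem \ref{product} and Lemma \ref{sections}, it lifts to a class $\alpha^\circ\in H_k(\M^\circ)$. Proposition \ref{homotopy} gives $\alpha+\delta=u_*+z_*\alpha^\circ$. The same proposition, applied at the chosen point of $p^{-1}(F_0)$, gives a path from $(F_0,\delta)$ to $u_*+z_0$. The action of $\cC$ is continuous, so
\[
\alpha+\delta+z_0=\iota_*(z_*\alpha^\circ+\delta).
\]
Thus a translate of $\alpha$ lies in the image of $\iota_*$. \\

\noindent\emph{Injectivity.} Let $\cC_\beta$ be the Chow variety of class $\beta=c_2-c_2(F_0)$. Suppose $\alpha\in H_k(\cC_\beta)$ satisfies $\iota_*\alpha=0$. We have to show that a translate of $\alpha$ is zero.

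Let $Y\subset\M(c_2,c_3)$ be the preimage of $\iota(\cC_\beta)$. It is homeomorphic to a Quot scheme of $F_0$. Theorem \ref{product} identifies $H_k(Y)\to H_k(\M(c_2,c_3))$ with the degree $k$ part of
\[
\iota_*\otimes1:H_*(\cC_\beta)\otimes\Lambda^\vee\to H_*(\U(c_2))\otimes\Lambda^\vee.
\]
So $\alpha$ has a lift to $H_k(Y)$ which vanishes in $H_k(\M)$. By Lemma \ref{sections}, it has a lift $\alpha^\circ\in H_k(p^{-1}Y)$ which vanishes in $H_k(\M^\circ)$. In particular $z_*\alpha^\circ=0$.

Passing from $E$ to $E^{**}\cong F_0$ defines a continuous map $w:p^{-1}Y\to p^{-1}(F_0)$. The exact sequence
\[
0\to E/V\to E^{**}/V\to E^{**}/E\to0
\]
shows that $z=\gamma(E)+z\circ w$ on $p^{-1}Y$. The space $p^{-1}(F_0)$ is acyclic in degrees $\leq k$. By the K\"unneth formula, $z_*\alpha^\circ=\alpha+z_0$. Hence this translate of $\alpha$ is zero.
\end{proof}

\section{Projective space and other 3-folds}

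\noindent\emph{The case $X=\PP^3$.} Lawson proved that the direct limit of the Chow varieties $\cC_d$ of degree $d$ cycles in $\PP^3$, under addition of a line, is homotopy equivalent to $K(\Z,2)\times K(\Z,4)$ \cite{Law}.

\begin{proof}[Proof of Corollary \ref{P3}]
Each $\cC_d$ is connected, so every translation is homotopic to the addition of a multiple of a fixed line. By Theorem \ref{main} and Lawson's theorem,
\[
\varprojlim_{c_2}H^*(\U(c_2))\cong\Q[x_2,x_4],\qquad\deg x_i=i.
\]
The algebra $\Lambda$ has two generators of degree $2$, three of degree $4$, and four of each even degree $\geq6$. Now apply Theorem \ref{product}.
\end{proof}

Take $r=2$ and $c_1=-1$. The space $\U(c_2)$ is partitioned into the semialgebraic sets $\N(c_2-d,c_3)\times\cC_d$, and $e(\cC_d)=\binom{d+5}{5}$ \cite{LY}. In terms of the polynomials $\mathsf Z^{\mathrm{refl}}_{-1,c_2}(q)=\sum_{c_3}e(\N(c_2,c_3))q^{c_3}$ computed in \cite{GK}, we get
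\[
e(\U(c_2))=\sum_{d\geq0}\binom{d+5}{5}\,\mathsf Z^{\mathrm{refl}}_{-1,c_2-d}(1).
\]
For $c_2=1,2,3$ this equals $4$, $48$, $260$.

For $c_2=1$ we have $\U(1)=\N(1,1)\cong\PP^3$, and the fibres of $u$ are Quot schemes of $(1-c_3)/2$ points \cite{ABJR}. So Proposition \ref{points} gives an explicit range. If $(1-c_3)/2\geq k^2+k$, then the Poincar\'e polynomial of $\M(1,c_3)$ agrees modulo $t^k$ with
\[
\frac{(1-t^2)(1-t^4)(1-t^8)}{\prod_{j>0}(1-t^{2j})^4}=1+3t^2+9t^4+\cdots.
\]

\noindent\emph{Arbitrary 3-folds.} The rational homology of the identity component of $\mathcal Z_1(X)$ is the free graded commutative algebra on its rational homotopy groups. So Theorems \ref{main} and \ref{product} identify the limit of the homology of the spaces $\M(c_2,c_3)$, on each connected component, with
\[
\Sym\Big(\bigoplus_{i\geq1}L_1H_{2+i}(X)\otimes\Q\Big)\otimes\Lambda^\vee,
\]
where $L_1H_{2+i}(X)$ is placed in degree $i$. The components are indexed by the group $L_1H_2(X)$ of 1-cycles modulo algebraic equivalence \cite{Fri}.

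This has two consequences. First, the dependence on the polarization observed on $\PP^2\times\PP^1$ in \cite{GK} leaves no trace in the limit. Second, in contrast with Taubes' theorem, the limit need not be the homology of a space of continuous maps from $X$ to a classifying space. On a very general quintic, homologically trivial 1-cycles modulo algebraic equivalence form a group of infinite rank \cite{Cle}. The limit therefore has infinitely many connected components with the same Chern classes.

\begin{thebibliography}{AGMMR}

\bibitem[ABJR]{ABJR} C.~Almeida, N.~Bignami, M.~Jardim and A.~T.~Ricolfi, \emph{Moduli spaces of rank 2 sheaves on $\PP^3$ via Quot schemes}, arXiv:2611.01961.

\bibitem[AJ]{AJ} M.~F.~Atiyah and J.~D.~S.~Jones, \emph{Topological aspects of Yang--Mills theory}, Comm. Math. Phys. 61 (1978).

\bibitem[AGMMR]{AGMMR} A.~Aumonier, M.~Graffeo, S.~Monavari, R.~Moschetti and A.~T.~Ricolfi, \emph{Motivic and cohomological stabilisation of the Quot scheme of points}, arXiv:2601.20804.

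\bibitem[BHMM]{BHMM} C.~P.~Boyer, J.~C.~Hurtubise, B.~M.~Mann and R.~J.~Milgram, \emph{The topology of instanton moduli spaces I: the Atiyah--Jones conjecture}, Ann. of Math. 137 (1993).

\bibitem[Bru]{Bru} G.~W.~Brumfiel, \emph{Quotient spaces for semialgebraic equivalence relations}, Math. Z. 195 (1987).

\bibitem[Cle]{Cle} H.~Clemens, \emph{Homological equivalence, modulo algebraic equivalence, is not finitely generated}, Publ. Math. IH\'ES 58 (1983).

\bibitem[CW]{CW} I.~Coskun and M.~Woolf, \emph{The stable cohomology of moduli spaces of sheaves on surfaces}, J. Differential Geom. 121 (2022).

\bibitem[Del]{Del} P.~Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES 44 (1974).

\bibitem[FF]{FF} W.~Feit and N.~J.~Fine, \emph{Pairs of commuting matrices over a finite field}, Duke Math. J. 27 (1960).

\bibitem[Fri]{Fri} E.~M.~Friedlander, \emph{Algebraic cycles, Chow varieties, and Lawson homology}, Compositio Math. 77 (1991).

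\bibitem[FW]{FW} E.~M.~Friedlander and M.~E.~Walker, \emph{Semi-topological $K$-theory using function complexes}, Topology 41 (2002).

\bibitem[Gai]{Gai} D.~Gaitsgory, \emph{Contractibility of the space of rational maps}, Invent. Math. 191 (2013).

\bibitem[GK]{GK} A.~Gholampour and M.~Kool, \emph{Stable reflexive sheaves and localization}, J. Pure Appl. Algebra 221 (2017).

\bibitem[GKY]{GKY} A.~Gholampour, M.~Kool and B.~Young, \emph{Rank 2 sheaves on toric 3-folds: classical and virtual counts}, Int. Math. Res. Not. (2018).

\bibitem[Got]{Got} L.~G\"ottsche, \emph{Theta functions and Hodge numbers of moduli spaces of sheaves on rational surfaces}, Comm. Math. Phys. 206 (1999).

\bibitem[GSTW]{GSTW} D.~Greb, B.~Sibley, M.~Toma and R.~Wentworth, \emph{Complex algebraic compactifications of the moduli space of Hermitian--Yang--Mills connections on a projective manifold}, Geom. Topol. 25 (2021).

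\bibitem[GT]{GT} D.~Greb and M.~Toma, \emph{Compact moduli spaces for slope-semistable sheaves}, Algebr. Geom. 4 (2017).

\bibitem[Hor]{Hor} G.~Horrocks, \emph{A construction for locally free sheaves}, Topology 7 (1968).

\bibitem[HJNTY]{HJNTY} M.~Hoyois, J.~Jelisiejew, D.~Nardin, B.~Totaro and M.~Yakerson, \emph{The Hilbert scheme of infinite affine space and algebraic $K$-theory}, arXiv:2002.11439.

\bibitem[KS]{KS} M.~Kashiwara and P.~Schapira, \emph{Sheaves on manifolds}, Springer (1990).

\bibitem[Lan]{Lan} A.~Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. 159 (2004).

\bibitem[Law]{Law} H.~B.~Lawson, \emph{Algebraic cycles and homotopy theory}, Ann. of Math. 129 (1989).

\bibitem[LY]{LY} H.~B.~Lawson and S.~S.-T.~Yau, \emph{Holomorphic symmetries}, Ann. Sci. \'Ecole Norm. Sup. 20 (1987).

\bibitem[Nee]{Nee} A.~Neeman, \emph{The topology of quotient varieties}, Ann. of Math. 122 (1985).

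\bibitem[Tau]{Tau} C.~H.~Taubes, \emph{The stable topology of self-dual moduli spaces}, J. Differential Geom. 29 (1989).

\end{thebibliography}

\end{document}
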